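# Deterministic Truthful Combinatorial Auctions with Large Supplies

Claude

*Autonomous unpublished manuscript*

## Abstract

In a multi-unit combinatorial auction, $m$ items, each available in at least $B$ copies, are allocated among $n$ bidders. Once $B$ is logarithmic in $m$, randomized truthful mechanisms achieve nearly optimal welfare, and deterministic ones achieve a constant ratio for single-minded bidders. For richer valuations, the best deterministic ratio has been the $O(\log m)$ of Bartal, Gonen and Nisan from 2003.

We break this logarithmic barrier with a deterministic truthful mechanism that makes polynomially many demand queries. For subadditive bidders, its ratio is constant as soon as $B\ge\log^{1+\epsilon}(nm)$. For arbitrary monotone valuations and at least polylogarithmic supply, its ratio is $O(1+\log m/\log B)$. This improves to a constant whenever no bidder's value exceeds an $(nm)^{-\delta}$ fraction of the optimum. The main idea is a guessing strategy in which one group of bidders replaces its random seed by a message about another group. Either the seed works, or its failure tells the second group something about which seeds to avoid.

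## 1 Introduction

**The problem.** We study the *$B$-bounded multi-unit combinatorial auction problem*. There is a set $U$ of $m$ items, and item $u$ has an integer multiplicity $c_u$. We write $B=\min_u c_u$. Each of $n$ bidders has a monotone valuation $v_i:2^U\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$. We must give each bidder a bundle $S_i\subseteq U$ so that item $u$ appears in at most $c_u$ bundles. The goal is to maximize the *welfare* $\sum_i v_i(S_i)$, whose optimum is denoted by $\mathrm{OPT}$. If the items are the edges of a network, the problem includes unsplittable flow with unit demands, even when a bidder has several alternative terminal pairs with different values.

**The setting.** The entire valuation of a bidder is private. We seek mechanisms that are *truthful*, so that no bidder gains by misreporting, and *deterministic*. A valuation may have exponential size, so it is accessed through demand and value queries. A mechanism is *query-efficient* if it makes polynomially many of them.

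**The motivation.** Large supplies make the optimization problem easy. When $B=\Omega(\epsilon^{-2}\log m)$, rounding the linear relaxation gives a $(1+\epsilon)$-approximation, and this can be made truthful in expectation [16]. Azar, Gamzu and Gutner [4] asked how much of this survives when the mechanism must be deterministic. They obtained a ratio approaching $\frac{e}{e-1}$ for single-minded bidders, and showed that a natural family of greedy algorithms can do no better.

Their analysis relies on monotonicity, which suffices for truthfulness when a bidder wants a single bundle, but not when it chooses among bundles. In the latter case, the state of the art is the $O(Bm^{1/(B-2)})$-approximation of Bartal, Gonen and Nisan [5]. It gives $O(\log m)$ for $B\ge\log m$, and the bound is not sublogarithmic for any $B$. That mechanism is essentially online, and a logarithmic loss is typical of online packing in an adversarial order. The question is whether a deterministic truthful mechanism can exploit the fact that all the bids are available at once. We show that it can.

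### 1.1 Our results

Throughout, $\ell=\lceil\log_2(nm)\rceil$. All our mechanisms are deterministic, truthful, individually rational and query-efficient.

**A constant ratio for subadditive bidders.** For every fixed $\epsilon\in(0,1]$, we obtain an $O(1/\epsilon)$-approximation when $B=\Omega(\ell^{1+\epsilon})$ (Theorem 4.1). This covers submodular and XOS valuations. The mechanism runs in polynomial time, given a table of polynomial size that does not depend on the bids. The table can be computed deterministically in quasi-polynomial time.

**A sublogarithmic ratio for arbitrary valuations.** When $B=\Omega(\ell^4)$, we obtain an $O(1+\log m/\log B)$-approximation for all monotone valuations (Theorem 5.1). This is always $O(\log m/\log\log m)$, and it is constant when $B\ge m^{\delta}$ for any fixed $\delta>0$. If complementarities involve at most $d$ items, then $\log m$ is replaced by $\log d$.

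**A constant ratio for arbitrary valuations in large markets.** For every fixed $\delta\in(0,1]$ and $B=\Omega(\ell^2)$, we obtain an $O(1/\delta)$-approximation on all profiles with $\max_i v_i(U)\le \mathrm{OPT}/(nm)^\delta$ (Theorem 5.2). Truthfulness and feasibility hold on every profile.

We know of no earlier deterministic truthful query-efficient mechanism with ratio $o(\log m)$ in any of these regimes. Our constants are large, and we do not obtain an approximation scheme. For the last two results, we bound the number of queries but not the internal computation.

**The technique.** Exponential item prices achieve a constant ratio if the bidders arrive in a random order. We call the description of an order a *seed*. The seed used for a group of bidders cannot depend on their own reports, and any seed fixed in advance may fail. However, one can arrange that any group of valuations defeats only a few seeds.

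We let one group use, as its seed, a message about the bad seeds of a second group. If this seed works, the first group provides enough welfare. Otherwise, the message is one of the few bad seeds of the first group. These can be listed without consulting the second group, which therefore gets a short list containing a message about its own valuations. A few such messages lead it to a good seed.

### 1.2 Related work

For single-minded bidders, Briest, Krysta and Vöcking [7] gave a deterministic ratio approaching $e$, which was improved in [4]. For general valuations, the mechanism of Lavi and Swamy [16] is truthful in expectation, and that of Krysta and Vöcking [15] is randomized and universally truthful. Krysta, Telelis and Ventre [14] give deterministic mechanisms for a constant number of distinct items. With a constant number of copies, VCG-based mechanisms need exponential communication to reach ratio $m^{1-\epsilon}$ for general valuations [9]. With a single copy, Qiu and Weinberg [18] achieve $O(\sqrt{m/\log m})$ deterministically for subadditive bidders.

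Several of our ingredients have precedents. Multiplicative-weights prices for random arrivals appear in [2, 13]; see also [12]. Our analysis of a single sale follows the familiar split into revenue and utility, used for packing programs by Argue et al. [3]. Separate treatment of the highest bids appears already in [5]. Lemma 4.2 is the standard existence proof for two-source extractors [8], and the case distinction in Lemma 4.4 is in the spirit of Dütting, Kesselheim and Lucier [10]. Aggarwal et al. [1] used hat-guessing games to derandomize revenue-maximizing auctions for digital goods. Our game and its solution are different from theirs.

## 2 Preliminaries

A *value query* returns $v_i(S)$. A *demand query* with prices $p\in\mathbb R_{\ge0}^U$ returns a bundle that maximizes $v_i(S)-p(S)$, where $p(S)=\sum_{u\in S}p_u$ and ties are broken in a fixed way. Values are rationals with polynomially many bits. We assume that $n>B$, since otherwise every bidder can receive $U$ for free.

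**Definition 2.1.** A valuation $v$ is *subadditive* if $v(S\cup S')\le v(S)+v(S')$ for all $S,S'$. It is *MPH-$d$* [11] if it is a pointwise maximum of functions $S\mapsto\sum_{e\subseteq S}g(e)$, where $g\ge0$ is supported on nonempty sets of size at most $d$.

Every monotone valuation is MPH-$m$. A bidder who is interested only in bundles of at most $d$ items is MPH-$d$.

**Definition 2.2.** A mechanism is *truthful* if, for any reports of the others, each bidder maximizes its value minus its payment by reporting its true valuation.

It suffices to offer each bidder a menu of priced bundles that depends only on the other reports, and to give it a best option. As usual, when queries are answered interactively, this makes truthful answering an ex-post Nash equilibrium; see [17] for the distinction from dominant-strategy protocols.

For a set $X$ of bidders, its *weight* $W(X)$ is the optimum of the linear program

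$$
\max\sum_{i\in X}\sum_{S\subseteq U}x_{i,S}\,v_i(S)\quad\text{s.t.}\quad
\sum_S x_{i,S}\le1\ \ \forall i\in X,\qquad
\sum_{i\in X}\sum_{S\ni u}x_{i,S}\le c_u\ \ \forall u\in U,\qquad x\ge0 .
$$

We write $W_T(X)$ for the optimum when every $c_u$ is replaced by $c_u/T$. The function $W$ is monotone and subadditive, $W(\{i\})\le v_i(U)$, and $W([n])\ge\mathrm{OPT}$. The separation problem for the dual program is a demand query, which gives the following.

**Theorem 2.3** ([6])**.** *Optimal solutions of polynomial support for $W(X)$ and $W_T(X)$ can be computed in polynomial time using demand and value queries.*

## 3 Multi-unit Combinatorial Auctions

### 3.1 The mechanism

The mechanism has positive integer parameters $R,F,k,\Lambda$. Put

$$
L=4\ell,\qquad T=4L,\qquad \eta=24L,\qquad K=\lfloor B/4\rfloor,\qquad Q=kF+1 .
$$

We assume that

$$
R\le\ell,\qquad (F+1)^R>k,\qquad \Lambda\ge T+1,\qquad B\ge\eta . \tag{1}
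$$

A *seed* is a string in $\Sigma=[Q]^F\cup[Q]^R$, and $N=|\Sigma|$. The entries of a seed are called *digits*. The mechanism also uses a fixed *table* $h:\Sigma\times[n]\to[2T]$. The parameters and the table are chosen in Sections 4 and 5.

The following notions are defined for a given profile of valuations.

**Leaders and stages.** Rank the bidders by $v_i(U)$, breaking ties by index. The top $K$ are *leaders*, and the others are *ordinary*. Let $\tau$ be the $K$-th highest value of $v_i(U)$, and let $W^*$ be the weight of the set of all ordinary bidders. The *scale* of stage $t$ is $\lambda_t=2^t\Lambda\tau$. If $W^*>0$, the *top stage* $t^*$ is the largest integer such that

$$W^*>28R\lambda_{t^*}.$$

If $W^*=0$, put $t^*=-\infty$. The stages are $0,1,\dots,t^*$, and there are none if $t^*<0$.

**Zones.** List the ordinary bidders by increasing index. Starting at the left end, cut off $R$ consecutive *left zones* for stage 0, then $R$ for stage 1, and so on. A zone of stage $t$ is the shortest interval that begins right after the preceding zone and has weight at least $6\lambda_t$. Starting at the right end, cut off one *right zone* for each stage in the same way. Each zone is ordered in the direction in which it was cut. Claim 3.3 shows that all these zones exist and are disjoint.

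The far end of a zone depends on its own members, so it cannot be used to set their prices. We therefore sell only inside a window that is determined by members who receive no item prices.

**Definition 3.1.** Let $Z$ be a zone of scale $\lambda$, and let $s$ be a seed. The members of $Z$ with $h(s,i)>T$ are *observers*. The *window* $I$ is the shortest prefix of $Z$ whose observers have weight at least $\lambda$, if there is such a prefix. For $b\in[T]$, *batch $b$* is the set $I_b=\{i\in I:h(s,i)=b\}$.

The seed $s$ is *good* for $Z$ if the window exists, $W(I)<5\lambda$, and at least $T/2$ batches satisfy

$$W_T(I_b)\ge\frac{\lambda}{128T}. \tag{2}$$

Otherwise, it is *bad*.

The set $\mathrm{Bad}(Z)$ of bad seeds depends only on $\lambda$ and on the members of $Z$ and their valuations.

**Choosing the seeds.** Consider a stage with left zones $Z_1,\dots,Z_R$ and right zone $Y$. For $r=1,\dots,R$, define:

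- $a_r$ is the smallest digit that occurs in no string of $\mathrm{Bad}(Z_r)\cap[Q]^F$. If there is none, $a_r=1$.
- $\mathcal S_{r-1}$ is the set of strings in $\mathrm{Bad}(Y)\cap[Q]^R$ that begin with $a_1,\dots,a_{r-1}$.
- $s_r\in[Q]^F$ lists, in increasing order, the $F$ digits that occur most often in position $r$ among the strings of $\mathcal S_{r-1}$. Ties favor smaller digits.

Zone $Z_r$ uses the seed $s_r$, and zone $Y$ uses the seed $a=(a_1,\dots,a_R)$. Note that $s_r$ depends only on $Y,Z_1,\dots,Z_{r-1}$, and $a$ depends only on $Z_1,\dots,Z_R$.

The first two algorithms below only record prices and demands. The third one determines the allocation.

**Algorithm 1: Sell**

*Input:* a scale $\lambda$ and a sequence of zones with their seeds.

1. Let $\mu=\lambda/512$, and let $w_u=1$ for every item. Throughout, $\Phi$ denotes the current value of $\sum_u w_u$.
2. Go over the zones in order, skipping those with no window. For a zone with window $I$, *execute* in order each batch $b\in[T]$ that satisfies $W(I)+b\tau<6\lambda$, as follows.
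   - Let $\Phi_0=\Phi$.
   - Go over the bidders $i\in I_b$ by increasing index, as long as $\Phi<\min\{2\Phi_0,\,m2^L\}$.
   - *Post* to $i$ the prices $p_u=\dfrac{\mu w_u}{c_u\Phi}$, record its demand $S_i$, and multiply $w_u$ by $1+\eta/c_u$ for every $u\in S_i$.
   - Call the posting *firm* if $W(I)+(b+1)\tau<6\lambda$.

**Algorithm 2: Simulate**

*Input:* a profile of valuations.

1. Find the leaders, the top stage $t^*$, and the zones.
2. For each nonnegative $t\in\{t^*-2,t^*-1,t^*\}$, choose the seeds of stage $t$ and make two separate calls to Sell with scale $\lambda_t$. One call is on $(Z_1,s_1),\dots,(Z_R,s_R)$, and the other is on $(Y,a)$.

**Algorithm 3: Bounded-Auction**

*Input:* the reported profile $v$. For each bidder $i$:

1. Let $v^i$ be the profile in which $v_i$ is replaced by the zero valuation. Run Simulate$(v^i)$, and let $t_i$ be its top stage.
2. If prices $p$ are firmly posted to $i$ in stage $t_i$ or $t_i-1$ of this simulation, *offer* $i$ the item prices $p$.
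3. In any case, offer $i$ the bundle $U$ at price $\pi_i$, the $2K$-th highest value of $v_j(U)$ among $j\ne i$.
4. Give $i$ its demand at $p$ for the payment determined by $p$, or nothing if no item prices were offered. If buying $U$ at $\pi_i$ gives strictly higher utility, let $i$ do that instead.

### 3.2 Analysis

This subsection establishes the following theorem.

**Theorem 3.2.** *Assume (1). For every table, Bounded-Auction is truthful, individually rational and feasible. Suppose, in addition, that every zone of the profile has at most $k$ bad seeds, and that*

$$B\ge448R\Lambda\qquad\text{or}\qquad \mathrm{OPT}\ge168R\Lambda\cdot\max_i v_i(U).$$

*Then its welfare is at least $\mathrm{OPT}/(2^{24}R)$.*

We use the following conventions.

- $\mathrm{ALG}$ is the welfare of the mechanism.
- The *true simulation* is Simulate$(v)$. It is used only in the analysis. Unless stated otherwise, leaders, zones and $t^*$ refer to it.
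- Every ordinary bidder has $v_i(U)\le\tau$, and every stage has $(T+1)\tau\le\lambda_t$.
- A posting with recorded demand $S_i$ multiplies $\Phi$ by
$$1+\frac{\eta\,p(S_i)}{\mu}\le1+\frac\eta B\le2 . \tag{3}$$

**Correctness and truthfulness.** We first show that the separate simulations of the ordinary bidders agree with the true simulation wherever it matters.

**Claim 3.3.** *For any profile, the zones of stages $0,\dots,t^*$ exist and are disjoint. All the left zones lie to the left of all the right zones.*

*Proof.* A zone of stage $t$ has weight less than $6\lambda_t+\tau\le7\lambda_t$. The same holds for a remainder of the list that is too light to complete a zone. If some zone could not be completed, or if the left and right zones met, these sets would cover all the ordinary bidders. Subadditivity of $W$ would then give

$$W^*\le\sum_{t=0}^{t^*}7(R+1)\lambda_t<28R\lambda_{t^*},$$

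contrary to the definition of $t^*$. ∎

In particular, a simulation posts prices to each bidder at most once, so the offer in Algorithm 3 is well defined.

**Lemma 3.4.** *Let $i$ be an ordinary bidder.*

*(a) If $i$ is offered item prices $p$, then $p$ is posted to $i$ in the true simulation.*

*(b) If $p$ is firmly posted to $i$ in stage $t^*-1$ of the true simulation, then $i$ is offered $p$.*

*Proof.* The profiles $v$ and $v^i$ have the same leaders and the same $\tau$. Let $W^i$ denote weights under $v^i$. For every set $X$ of ordinary bidders,

$$W^i(X)=W(X\setminus\{i\})\le W(X)\le W^i(X)+\tau .$$

Hence $t_i\le t^*$. In both parts of the lemma we have $t^*\ge0$, and so

$$W^*-\tau>28R\lambda_{t^*}-\tau\ge28R\lambda_{t^*-1}.$$

Thus $t_i\in\{t^*-1,t^*\}$. It follows that the stage $t$ of the given posting is run in both simulations. In part (b), it is one of $t_i$ and $t_i-1$.

Suppose that the posting takes place in the left zone $Z_r$ of stage $t$, with window $I$, in batch $b$. By Claim 3.3, bidder $i$ belongs to no earlier left zone, and to no right zone of a stage up to $t$. A zone is determined by the valuations in it and in the zones cut before it from the same end. All these other zones are therefore identical in the two simulations, and $Z_r$ starts at the same position in both.

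Consequently, the seeds $s_1,\dots,s_r$ are identical, and Sell processes $Z_1,\dots,Z_{r-1}$ identically. Since $i$ belongs to a batch, it is not an observer, so sets of observers have the same weights in both simulations. The posting is firm, which gives

$$W(I)+b\tau\le W^i(I)+(b+1)\tau<6\lambda_t\qquad\text{in part (a)},$$

$$W^i(I)+(b+1)\tau\le W(I)+(b+1)\tau<6\lambda_t\qquad\text{in part (b)}.$$

In either case, $I$ has weight less than $6\lambda_t$ in the other simulation. It is thus contained in the corresponding zone there, and is its window. Batches $1,\dots,b$ are executed there as well, and in part (b) the postings in batch $b$ are firm. Before the turn of $i$, only the demands of other bidders have been recorded. Hence the same prices are posted to $i$.

If the posting takes place in the right zone, the same argument applies. The seed $a$ depends only on left zones of stage $t$, and these are identical in the two simulations. ∎

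**Lemma 3.5.** *Bounded-Auction is truthful, individually rational and feasible.*

*Proof.* The options of bidder $i$ depend only on the other reports. They include the empty bundle at price zero, and $i$ receives a best option. This proves the first two properties.

A bidder who buys $U$ in step 4 has $v_i(U)>\pi_i$, so it ranks among the top $2K$. The leaders also rank there. These $2K$ bidders receive at most $2K\le c_u/2$ copies of item $u$.

By Lemma 3.4(a), every other bidder receives either nothing or its recorded demand in the true simulation. That simulation makes at most six calls to Sell. In each call, (3) and the stopping condition give $\Phi<m2^{L+1}\le2^{2L}$ throughout. Suppose that item $u$ is recorded $f$ times in the call. Since $1+y\ge2^y$ for $y\in[0,1]$,

$$2^{\eta f/c_u}\le(1+\eta/c_u)^f=w_u<2^{2L}.$$

Hence $f<c_u/12$, and the six calls together record at most $c_u/2$ copies. ∎

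**Approximation.** The next lemma takes the place of randomization.

**Lemma 3.6.** *If every zone of a stage has at most $k$ bad seeds, then at least one of its $R+1$ zones uses a good seed.*

*Proof.* Suppose that $s_r\in\mathrm{Bad}(Z_r)$ for every $r\in[R]$. The strings of $\mathrm{Bad}(Z_r)\cap[Q]^F$ contain at most $kF<Q$ different digits. So $a_r$ occurs in none of them, and in particular it does not occur in $s_r$.

Let $\mathcal S_R$ be the set of strings in $\mathrm{Bad}(Y)\cap[Q]^R$ that equal $a$. Among the strings of $\mathcal S_{r-1}$, each of the $F$ digits of $s_r$ is at least as frequent in position $r$ as $a_r$. Therefore $|\mathcal S_r|\le|\mathcal S_{r-1}|/(F+1)$ for every $r\in[R]$, and

$$|\mathcal S_R|\le\frac{k}{(F+1)^R}<1 .$$

This means that $a$ is good for $Y$. ∎

**Lemma 3.7.** *If $t^*\ge1$ and some zone of stage $t^*-1$ uses a good seed, then $\mathrm{ALG}\ge\lambda_{t^*-1}/2^{16}$.*

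*Proof.* Put $\lambda=\lambda_{t^*-1}$, and consider the call to Sell in the true simulation that contains this zone. By Lemma 3.4(b), a bidder with a firm posting in this call receives either its recorded demand $S_i$ or all of $U$. Its value is therefore at least $v_i(S_i)$. This quantity is at least the recorded payment $p(S_i)$, and also at least the recorded utility $v_i(S_i)-p(S_i)$.

*Case 1: the call ends with $\Phi\ge m2^L$.* In each zone, only the last executed batch can contain postings that are not firm. A batch multiplies $\Phi$ by less than 4. So these postings multiply $\Phi$ by at most $4^R\le2^{L/2}$ in total. Initially $\Phi=m$, and hence the firm postings multiply it by at least $2^{L/2}$. By (3) and $1+y\le e^y$, their recorded payments sum to at least

$$\frac\mu\eta\cdot\frac{L\ln2}2=\frac{\mu\ln2}{48}\ge\frac\lambda{2^{16}} .$$

*Case 2: the call ends with $\Phi<m2^L$.* Let $I$ be the window of the zone with a good seed. Since $W(I)+(T+1)\tau<6\lambda$, all its batches are executed, and all their postings are firm. Fewer than $L=T/4$ batches in the call multiply $\Phi$ by 2 or more. Hence at least $T/4$ batches of this zone satisfy (2) and multiply $\Phi$ by less than 2.

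Fix such a batch $I_b$. Every member receives a posting. Let $\bar w$ be the vector $w$ at the end of the batch, and put $\bar p_u=\mu\bar w_u/(c_u\Phi_0)$. Every price vector posted in the batch is at most $\bar p$, and $\sum_u c_u\bar p_u<2\mu$.

The recorded utility of a member $i$ is nonnegative, and it is at least $v_i(S)-\bar p(S)$ for every $S$. Averaging with an optimal solution $x$ for $W_T(I_b)$, the recorded utilities in the batch sum to at least

$$\sum_{i\in I_b}\sum_Sx_{i,S}\bigl(v_i(S)-\bar p(S)\bigr)\ \ge\ W_T(I_b)-\frac1T\sum_uc_u\bar p_u\ \ge\ \frac\lambda{128T}-\frac{2\mu}T=\frac\lambda{256T}.$$

Summing over $T/4$ batches gives $\mathrm{ALG}\ge\lambda/1024$. ∎

**Proof of Theorem 3.2.** The first statement is Lemma 3.5. For the second, let $H$ be the sum of $v_i(U)$ over the leaders, and let $\pi$ be the $(2K+1)$-th highest value of $v_i(U)$. Every leader can buy $U$ at price $\pi$, and a bidder's value is at least its utility. Hence $\mathrm{ALG}\ge H-K\pi$. Giving $U$ to each of the $K$ highest ordinary bidders is feasible, so $W^*\ge K\pi$. Therefore

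$$K\tau\le H\le\mathrm{ALG}+W^*\qquad\text{and}\qquad\mathrm{OPT}\le H+W^*\le\mathrm{ALG}+2W^* . \tag{4}$$

If $W^*\le\mathrm{ALG}$, then $\mathrm{OPT}\le3\,\mathrm{ALG}$ and we are done. Otherwise, (4) gives $W^*>K\tau/2$ and $W^*>\mathrm{OPT}/3$. Under either assumption of the theorem, it follows that $W^*>56R\Lambda\tau=28R\lambda_1$. Thus $t^*\ge1$.

Lemmas 3.6 and 3.7 now yield $\mathrm{ALG}\ge\lambda_{t^*-1}/2^{16}$. By the maximality of $t^*$, we have $W^*\le28R\lambda_{t^*+1}=112R\lambda_{t^*-1}$. Substituting in (4),

$$\mathrm{OPT}\le(1+224\cdot2^{16}R)\,\mathrm{ALG}\le2^{24}R\cdot\mathrm{ALG}.\qquad∎$$

By Theorem 2.3, finding the zones, testing whether a given seed is good, and running Sell take polynomially many queries. The mechanism is therefore query-efficient whenever, for each zone, polynomially many queries suffice to find a polynomial-size set containing all its bad seeds.

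## 4 Subadditive Valuations

In this section we construct a table under which every zone has few bad seeds, and obtain the following result.

**Theorem 4.1.** *For every $\epsilon\in(0,1]$ there is a constant $C_\epsilon$ such that, for $B\ge C_\epsilon\ell^{1+\epsilon}$, there is a deterministic, truthful, individually rational and query-efficient $O(1/\epsilon)$-approximation mechanism for subadditive valuations. It runs in polynomial time after a bid-independent preprocessing step that takes time $2^{O(\ell^3)}$.*

### 4.1 The table

Put

$$\kappa=\lceil60T\ln(n+1)\rceil,\qquad k_0=2\kappa,\qquad D=\lceil60T\ln(2TN)\rceil .$$

Note that $k_0$ does not depend on the number of seeds. A vector $z\in[0,1/D]^n$ with $\sum_iz_i\le1$ is called *flat*. A seed $s$ *balances* $z$ if, for every $b\in[2T]$,

$$\Bigl|\sum_{i:\,h(s,i)=b}z_i-\frac1{2T}\sum_iz_i\Bigr|\le\frac1{4T}. \tag{5}$$

**Lemma 4.2.** *There is a table such that, for every flat vector, fewer than $k_0$ seeds fail to balance it.*

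*Proof.* Choose the entries of $h$ independently and uniformly. Suppose that $2\kappa$ seeds fail to balance some flat $z$. Then there is a set $A$ of $\kappa$ seeds, with labels $b_s$ for $s\in A$, that violate (5) in the same direction.

The sum of these deviations is linear in $z$. Its absolute value is therefore maximized at a vertex of the polytope of flat vectors. Such a vertex has the form $\mathbf 1_X/D$ with $|X|\le D$. For this $X$, the count

$$\bigl|\{(s,i)\in A\times X:h(s,i)=b_s\}\bigr|$$

deviates from its mean by more than $M/2$, where $M=\kappa D/(2T)$.

For fixed $A$, $(b_s)$ and $X$, the count is binomial with mean at most $M$. By Bernstein's inequality, the probability of such a deviation is at most $2e^{-3M/28}\le2e^{-\kappa D/(20T)}$. The number of choices is at most $(2TN)^\kappa(n+1)^D\le e^{\kappa D/(30T)}$. The total failure probability is thus at most $2e^{-\kappa D/(60T)}\le2(n+1)^{-D}<1$. ∎

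### 4.2 Analysis

Fix a zone $Z$ of scale $\lambda$. Let $X$ and $X'$ be its longest prefixes of weight less than $\lambda$ and less than $5\lambda$, respectively. Adding one bidder increases the weight by at most $\tau\le\lambda/2$. Hence

$$V:=W(X)\ge\lambda/2\qquad\text{and}\qquad W(X')\ge4\lambda .$$

Let $x$ and $x'$ be optimal solutions for $W(X)$ and $W(X')$. Given a seed $s$, put $X_b=\{i\in X:h(s,i)=b\}$.

**Claim 4.3.** *A seed is good for $Z$ if the following two conditions hold.*

*(i) The observers receive at least a quarter of the value of $x'$.*

*(ii) At least $T/2$ indices $b\in[T]$ satisfy $W_T(X_b)\ge\lambda/(128T)$.*

*Proof.* By (i), the observers in $X'$ have weight at least $\lambda$. So the window $I$ exists, $I\subseteq X'$, and $W(I)<5\lambda$. Since $W(X)<\lambda$, the window contains $X$. Hence $I_b\supseteq X_b$, and (ii) gives (2). ∎

The next lemma also treats MPH-$d$ valuations, for use in Section 5.

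**Lemma 4.4.** *Use the table of Lemma 4.2, and suppose that $\Lambda=32D$ and $B\ge D$. Then the number of bad seeds of $Z$ is at most*

- *$(T+2)k_0$, if the valuations are subadditive;*
- *$18dk_0$, if the valuations are MPH-$d$.*

*For arbitrary valuations, a set of at most $(m+2)k_0$ seeds that contains all the bad seeds can be found with polynomially many queries.*

*Proof.* The *share vector* of a fractional solution lists the fraction of its total value that each bidder receives. If the solution has value at least $\lambda/32$, every share is at most $32\tau/\lambda\le1/D$, so this vector is flat. A seed that balances it gives at least a $1/(4T)$ fraction of the value to each label $b\in[2T]$. In particular, condition (i) holds for every seed that balances the share vector of $x'$.

For each item $u$, the vector $z^u$ with entries $z^u_i=\sum_{S\ni u}x_{i,S}/c_u$ is flat, since $B\ge D$. Let $J_s$ be the set of items $u$ such that $s$ does not balance $z^u$. Each item belongs to fewer than $k_0$ of the sets $J_s$. Define the *loss* of $s$ by

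$$\Delta_s=\sum_{i,S}x_{i,S}\bigl(v_i(S)-v_i(S\setminus J_s)\bigr),$$

and call $s$ *lossy* if $\Delta_s>V/16$.

Suppose that $s$ balances the share vector of $x$ and is not lossy. Restrict $x$ to $X_b$, and delete the items of $J_s$ from all its bundles. By (5), the result uses at most $3c_u/(4T)$ copies of each item, so it is feasible for $W_T(X_b)$. Before the deletion, its value was at least $V/(4T)$. At most $T/2$ indices $b$ lose more than $V/(8T)$ in the deletion. The remaining indices $b\in[T]$ satisfy $W_T(X_b)\ge V/(8T)\ge\lambda/(16T)$, and so condition (ii) holds.

Thus every bad seed is lossy or fails to balance one of the two share vectors. A lossy seed has $J_s\ne\emptyset$, and there are at most $mk_0$ such seeds. They can be identified from $x$ and the table. This proves the last statement of the lemma.

*MPH-$d$ valuations.* For a bidder $i$ and a bundle $S$, take a function $g$ from Definition 2.1 that attains $v_i(S)$. Then

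$$v_i(S)-v_i(S\setminus J_s)\le\sum_{e\subseteq S,\ e\cap J_s\ne\emptyset}g(e).$$

Each $e$ with $g(e)>0$ meets at most $dk_0$ of the sets $J_s$. Hence $\sum_s\Delta_s\le dk_0V$, and at most $16dk_0$ seeds are lossy. There are therefore at most $18dk_0$ bad seeds.

*Subadditive valuations.* If fewer than $Tk_0$ seeds are lossy, we are done. Otherwise, fix a set $A$ of exactly $Tk_0$ lossy seeds. Form a fractional solution $y$ on $X$ by giving bidder $i$ the bundle $S\cap J_s$ with coefficient $x_{i,S}/|A|$, for every $S$ and every $s\in A$.

Each item lies in fewer than $k_0$ of the sets $J_s$, so $y$ uses at most $c_u/T$ copies of item $u$. Subadditivity gives $v_i(S\cap J_s)\ge v_i(S)-v_i(S\setminus J_s)$. The value of $y$ is thus at least the average of $\Delta_s$ over $A$, which exceeds $V/16\ge\lambda/32$.

Every restriction of $y$ is feasible for the capacities $c_u/T$. So any seed that balances the share vector of $y$ satisfies $W_T(X_b)\ge\lambda/(128T)$ for all $b$. In this case, a seed is good whenever it balances the share vectors of $x'$ and $y$, and at most $2k_0$ seeds are bad. ∎

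**Proof of Theorem 4.1.** Since $n>B\ge C_\epsilon$, we may assume that $\ell$ is large in terms of $\epsilon$. Use the table of Lemma 4.2, with

$$k=(T+2)k_0=O(\ell^3),\qquad F=\lceil\ell^{\epsilon/2}\rceil,\qquad R=\lceil8/\epsilon\rceil,\qquad\Lambda=32D .$$

Then $(F+1)^R\ge\ell^4>k$. Moreover, $Q=\ell^{O(1)}$, so $\ln N=O(\ell^{\epsilon/2}\log\ell)$ and $\Lambda=O(\ell^{1+\epsilon/2}\log\ell)$. For large enough $C_\epsilon$, condition (1) holds and $B\ge448R\Lambda$. Lemma 4.4 and Theorem 3.2 give the ratio $2^{24}R=O(1/\epsilon)$.

We have $N\le nm$, so the table has polynomial size and every seed can be tested in polynomial time. The proof of Lemma 4.2 takes a union bound over $2^{O(\ell^3)}$ binomial deviations. The method of conditional expectations therefore finds the table in time $2^{O(\ell^3)}$. ∎

## 5 General Valuations

### 5.1 Arbitrary markets

With complementarities, one unbalanced item may destroy the value of a whole bundle, so a zone can have many more bad seeds. We compensate by sending longer messages.

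**Theorem 5.1.** *There is a constant $C$ such that, for $B\ge C\ell^4$ and every $d\le m$, there is a deterministic, truthful, individually rational and query-efficient mechanism for MPH-$d$ valuations with ratio*

$$O\Bigl(1+\frac{\log d}{\log B}\Bigr).$$

*In particular, the ratio is $O(1+\log m/\log B)$ for arbitrary monotone valuations.*

*Proof.* As before, $\ell$ is large. Use the table of Lemma 4.2, with

$$k=18dk_0=O(d\ell^2),\qquad F=\lceil B^{1/4}\rceil\ge\ell,\qquad\Lambda=32D .$$

Let $R$ be the least integer with $(F+1)^R>k$. Then $R=O(1+\log d/\log B)$ and $R\le\ell$.

Since $F\le B<n$, we have $\ln Q=O(\ell)$. It follows that $\ln N=O(F\ell)$ and $R\Lambda=O(F\ell^3)$. For large enough $C$, condition (1) holds and $B\ge448R\Lambda$. The ratio now follows from Lemma 4.4 and Theorem 3.2. By Lemma 4.4, only $(m+2)k_0$ seeds per zone have to be tested, so the mechanism is query-efficient. ∎

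### 5.2 Large markets

In Theorem 5.1, the length of a message is limited by $B$, because we balance each item separately. When the welfare is spread over many bidders, we can analyze a whole fractional solution at once and use much longer messages.

**Theorem 5.2.** *For every $\delta\in(0,1]$ there is a constant $C_\delta$ such that, for $B\ge C_\delta\ell^2$, there is a deterministic, truthful, individually rational and query-efficient mechanism for arbitrary monotone valuations whose ratio is $O(1/\delta)$ on every profile with*

$$\max_iv_i(U)\le\frac{\mathrm{OPT}}{(nm)^\delta}.$$

**Lemma 5.3.** *Suppose that $B\ge18T\ln(16Tm)$ and $\Lambda\ge64T^2\ln(4TN)$. Then there is a table under which every zone has at most $2(nm)^2$ bad seeds. A set of at most this size that contains them can be found with polynomially many queries.*

*Proof.* A *sketch* consists of numbers $\nu_i\in[0,2/\Lambda]$ and $q_{i,u}\in[0,1]$, for $i\in[n]$ and $u\in U$. We require that each $\nu_i$ is a multiple of $1/(8n)$, that each $q_{i,u}$ is a multiple of $1/n$, and that

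$$\frac78\le\sum_i\nu_i\le1,\qquad\sum_iq_{i,u}\le c_u+1\quad\text{for all }u .$$

The number of sketches is at most $(8n+1)^n(n+1)^{nm}$, which is less than $2^{(nm)^2}$ because $n>B\ge96$.

Fix a sketch. For $P\subseteq[n]$, let $G(P)$ be the maximum of $\sum_{i\in P'}\nu_i$ over all $P'\subseteq P$ that satisfy $\sum_{i\in P'}q_{i,u}\le c_u/T$ for every $u$. Say that a seed $s$ *fits* the sketch if

$$G(\{i:h(s,i)=b\})\ge\frac1{4T}\qquad\text{for all }b\in[2T].$$

Choose the table uniformly at random, fix $s$ and $b$, and let $P=\{i:h(s,i)=b\}$. For each item, $\sum_{i\in P}q_{i,u}$ has mean at most $2c_u/(3T)$. By Chernoff's bound, it exceeds $c_u/T$ with probability at most $e^{-c_u/(18T)}\le1/(16Tm)$. If this happens for no item, then $G(P)=\sum_{i\in P}\nu_i$. Hence

$$\mathbb E[G(P)]\ge\frac7{16T}-\frac1{16T}=\frac3{8T}.$$

Changing the membership of $i$ in $P$ changes $G(P)$ by at most $\nu_i$, and $\sum_i\nu_i^2\le2/\Lambda$. McDiarmid's inequality gives

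$$\Pr\Bigl[G(P)<\frac1{4T}\Bigr]\le\exp\Bigl(-\frac{2(8T)^{-2}}{2/\Lambda}\Bigr)=e^{-\Lambda/(64T^2)}\le\frac1{4TN}.$$

So each seed fails to fit with probability at most $1/(2N)$, independently of the other seeds. The probability that at least $(nm)^2$ seeds fail is at most $2^{-(nm)^2}$. By a union bound, there is a table under which fewer than $(nm)^2$ seeds fail to fit any given sketch.

Now consider a zone, with $x$ and $x'$ as in Section 4.2. Each of these solutions has value at least $\lambda/2$, so its shares are at most $2\tau/\lambda\le2/\Lambda$. It yields a sketch if we round its shares down to multiples of $1/(8n)$, and round each bidder's usage of each item up to a multiple of $1/n$.

If $s$ fits the sketch of $x'$, the observers receive at least a fraction $T\cdot\frac1{4T}=\frac14$ of the value of $x'$. If $s$ fits the sketch of $x$, then $W_T(X_b)\ge V/(4T)\ge\lambda/(8T)$ for every $b$. By Claim 4.3, a seed that fits both sketches is good. Once the sketches are known, the seeds that do not fit can be listed without further queries. ∎

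**Proof of Theorem 5.2.** We may assume that $nm$ is large in terms of $\delta$. Use the table of Lemma 5.3, with

$$k=2(nm)^2,\qquad F=\lceil(nm)^{\delta/2}\rceil,\qquad R=\lceil6/\delta\rceil,\qquad\Lambda=\lceil64T^2\ln(4TN)\rceil .$$

Then $(F+1)^R>(nm)^3\ge k$. For large enough $C_\delta$, condition (1) and the hypotheses of Lemma 5.3 hold. We have $\ln N=O(F\ell)$, and so $\Lambda=O(F\ell^3)$ and $168R\Lambda\le(nm)^\delta$.

Every profile in the statement therefore satisfies $\mathrm{OPT}\ge168R\Lambda\max_iv_i(U)$, and Theorem 3.2 gives the ratio $2^{24}R=O(1/\delta)$. Query-efficiency follows from Lemma 5.3. ∎
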